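\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}

\title{$\PSL_2(p)$ Subgroups of the Exceptional Group $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify up to conjugacy the Lie primitive subgroups of $E_8(\C)$ whose socle is $\PSL_2(p)$ for a prime $p$. They exist exactly for $p=13,19,29,31,41,61$. The first three primes give new Lie primitive subgroups, and new families of maximal subgroups $\PGL_2(13)$, $\PGL_2(19)$ and $\PSL_2(29)$ of the finite groups $E_8(q)$. We also show that, in every characteristic other than $p$, a maximal subgroup with socle $\PSL_2(p)$ comes from this list. In particular, $\PSL_2(7)$, $\PSL_2(11)$ and $\PSL_2(17)$ do not occur.
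\end{abstract}

A finite subgroup of an algebraic group is \emph{Lie primitive} if it lies in no proper closed subgroup of positive dimension. By theorems of Borovik \cite{Bor} and Liebeck and Seitz \cite{LS90,LS04}, the maximal subgroups of the finite exceptional groups of Lie type are known apart from certain almost simple groups. Deciding which of these occur is close to deciding which of them are Lie primitive.

Litterick \cite{Lit} and Craven \cite{CrAlt,CrPSL,CrMed} have removed most of the candidates, usually by finding a fixed line on a small module. The lists are now complete for $F_4$, $E_6$ and ${}^2\!E_6$ \cite{CrE6}, and nearly so for $E_7$ \cite{CrE7}. For $E_8$ the problem is open. The difficult candidates are small groups that fix no line on the Lie algebra, such as the copies of $\Alt(6)$ and $\Alt(7)$ left over in \cite{CrAlt}. In characteristic $0$ the module structure says nothing more about such a group. Knowing one embedding does not help either, since there might be others with the same character. For $\Alt(5)=\PSL_2(5)$ this was overcome by Lusztig \cite{Lus}, who proved that the fixed-point-free embedding is unique. It lies in $D_8$.

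Here we solve the problem for $\PSL_2(p)$, for every prime $p\geq 7$.

\begin{thm}\label{thm:complex}
Let $G=E_8(\C)$ and let $p\geq 7$ be a prime. The conjugacy classes of subgroups $H\cong\PSL_2(p)$ of $G$ with $C_G(H)=1$ are as in Table \ref{tab:main}.

A finite subgroup of $G$ with socle $\PSL_2(p)$ is Lie primitive if and only if it is $N_G(H)$ for one of these subgroups $H$, or is $H$ itself and $p\neq 13$. For $p=13$ the subgroup $H$ lies in $G_2F_4$.
\end{thm}

\begin{table}[ht]
\begin{center}
\begin{tabular}{ccc}
\hline $p$ & $N_G(H)$ & Number of classes\\ \hline
$13$ & $\PGL_2(13)$ & $3$\\
$19$ & $\PGL_2(19)$ & $3$\\
$29$ & $\PSL_2(29)$ & $3$\\
$31$ & $\PGL_2(31)$ & $3$\\
$31$ & $\PSL_2(31)$ & $2$\\
$41$ & $\PSL_2(41)$ & $3$\\
$61$ & $\PSL_2(61)$ & $1$\\ \hline
\end{tabular}
\end{center}
\caption{Subgroups $H\cong\PSL_2(p)$ of $E_8(\C)$ with trivial centralizer}\label{tab:main}
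\end{table}

This list controls all characteristics other than $p$, including those dividing $|H|$.

\begin{thm}\label{thm:cross}
Let $q$ be a power of a prime $\ell$, and let $p\geq 7$ be a prime different from $\ell$. Suppose that an almost simple group with socle $E_8(q)$ has a maximal subgroup with socle $H\cong \PSL_2(p)$. Then $H$ is a reduction modulo $\ell$ of a subgroup in Table \ref{tab:main}. In particular, $p$ is one of $13,19,29,31,41,61$.
\end{thm}

In the other direction, the first three rows give maximal subgroups.

\begin{thm}\label{thm:maximal}
Let $N$ be one of the groups below, let $\ell$ be a prime not dividing $|N|$, and let $q$ be the smallest power of $\ell$ satisfying the accompanying condition:
\begin{enumerate}
\item $N=\PGL_2(13)$ and $q\equiv\pm1\bmod 7$;
\item $N=\PGL_2(19)$ and $q\equiv\pm1\bmod 9$;
\item $N=\PSL_2(29)$, $q\equiv\pm1\bmod 7$ and $q$ is a square modulo $29$.
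\end{enumerate}
Then $E_8(q)$ has exactly three conjugacy classes of maximal subgroups isomorphic to $N$.
\end{thm}

Embeddings for $p=31,41,61$ were found by Cohen, Griess and Lisser \cite{CGL}, Serre \cite{Ser}, and Griess and Ryba \cite{GR98,GR01}. Their conjugacy was studied by computer in \cite{CGL,GR98,GR01}, and we include these primes for completeness. As far as we know, the subgroups in the first three rows of Table \ref{tab:main} have not appeared in the literature, and the primes $7$, $11$ and $17$ had not been excluded. An analogous subgroup $\PGL_2(13)$ of $E_7$ appears in \cite{CrE7}. Ongoing work of Craven on $E_8(q)$ is mentioned in \cite{BFL}; we have not seen it, and it may overlap with ours.

Two things are not done here. We do not classify $\PSL_2(p^a)$ for $a>1$. Also, for the finitely many $\ell$ that divide the order of a group in Table \ref{tab:main}, we do not decide which reductions are maximal.

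\bigskip

The starting point of the proof is Serre's construction in \cite{Ser}, which lifts the subgroup $\PSL_2(p)$ of a principal $A_1$ from characteristic $p$ to characteristic $0$. We show that every fixed-point-free embedding arises in this way from some $A_1$ subgroup, not necessarily principal, and then count the lifts. Modulo $p$ the deformation ring is defined by quadrics, so there are at most $2^h$ lifts, where $h$ is the dimension of the $1$-cohomology on the Lie algebra. For $p=7,11$ this is too few for the centralizer of the $A_1$ to permute them freely. For larger $p$, a Galois conjugation brings us to a case where $h\leq 1$.

We make no computer calculations, although some of the results that we quote, notably those of \cite{BT,CrMed}, depend on them.

\bigskip

Section \ref{sec:prelim} contains notation and preliminary results. Section \ref{sec:def} concerns deformation rings, and Section \ref{sec:charp} studies $\PSL_2(p)$ in characteristic $p$. In Section \ref{sec:types} we list the possible reductions modulo $p$. The three sections after that go through the primes and prove Theorem \ref{thm:complex}, and the last one proves Theorems \ref{thm:cross} and \ref{thm:maximal}.

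\section{Notation and preliminary results}\label{sec:prelim}

Throughout, $G$ is the split group of type $E_8$ over $\Z$, or its points over an algebraically closed field, and $L(G)$ is its Lie algebra. A subgroup of a reductive group $J$ is \emph{$J$-irreducible} if it lies in no proper parabolic subgroup. It is \emph{$J$-completely reducible} if it is irreducible in some Levi subgroup of $J$. We apply the same words to homomorphisms. The \emph{semisimplification} of a homomorphism is its projection to a Levi factor of a minimal parabolic subgroup containing its image.

Let $p\geq 7$ be a prime, let $H=\PSL_2(p)$, and write $n=(p-1)/2$. We use the following elements of $H$.
\begin{center}
\begin{tabular}{ccl}
\hline Label & Order & Description\\ \hline
$u$ & $p$ & the image of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$\\
$t$ & $n$ & a generator of the diagonal subgroup\\
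$t'$ & $n+1$ & a generator of a non-split torus\\
$w$ & $2$ & the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$\\ \hline
\end{tabular}
\end{center}
Write $B=\langle u,t\rangle$, and $L(i)$ for the simple $\SL_2$-module of highest weight $i$. We identify homomorphisms from $H$ with homomorphisms from $\SL_2(p)$ that kill the centre.

Set
\[ d(m)=8+2\sum_{j}\lfloor j/m\rfloor,\qquad j\in\{1,7,11,13,17,19,23,29\}.\]
By \cite{Law05}, an element of $G(\C)$ of order $m$ has a centralizer of dimension at least $d(m)$. This dimension is even.

\begin{lem}\label{lem:numerics}
Suppose that $H\leq G(\C)$ and $L(G)^H=0$. Then $p$ is one of $7$, $11$, $13$, $17$, $19$, $29$, $31$, $41$, $61$, and
\[ \dim L(G)^t=d(n),\qquad \dim L(G)^{t'}=d(n+1).\]
\end{lem}
\begin{proof}
From the character table of $H$, every non-trivial simple $\C H$-module $V$ satisfies
\begin{equation}\label{eq:dim}
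\dim V=\dim V^u+\frac n2\left(\dim V^t+\dim V^{t'}\right).
\end{equation}
Hence $248\geq d(p)+n(d(n)+d(n+1))/2$. The right-hand side is $246$ for $p=7$, is $244$ for $p=11$, and is $248$ for the other primes listed. It exceeds $248$ for $p=23,37,43,47,53,59$, and is at least $8+8n>248$ for $p>61$. Increasing $\dim L(G)^t$ or $\dim L(G)^{t'}$ adds at least $n$, which is too much in every case.
\end{proof}

Now let $J$ be a simple exceptional group in characteristic $p$. A homomorphism $\psi:\SL_2\to J$ is \emph{optimal} if its restriction to the diagonal torus is a cocharacter associated to the nilpotent element $e=d\psi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We need the following facts, the first two from \cite{Sei,McN} and the third from \cite{LS03,MT}.

\begin{itemize}
\item[(O1)] Every $x\in J$ of order $p$ is $\psi(u)$ for some optimal $\psi$. These $\psi$ are permuted regularly by the unipotent radical of $C_J(x)$, and $C_J(\psi(\SL_2))$ is a complement to this radical.
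\item[(O2)] For optimal $\psi$, the module $L(J)$ is tilting. Its weights are at most $2p-2$, and are given by the weighted Dynkin diagram of $x$, as in characteristic $0$. The map $\ad e$ is injective on the negative weight spaces, and its image contains the positive ones.
\item[(O3)] A $J$-completely reducible homomorphism $\SL_2\to J$ can be written in exactly one way as a product of commuting non-trivial optimal homomorphisms, composed with distinct powers of the Frobenius map.
\end{itemize}

The class of $x$ is \emph{even} if $\psi(-1)=1$. For an even class of $G$, let $a_j$ be the multiplicity in $L(G)$ of the Weyl character of highest weight $2j$. Then $\dim C_G(x)=\sum a_j$. Table \ref{tab:even} gives all even classes for which this is at most $60$, listing each $j$ with multiplicity $a_j$. The numbers $2j+1$ are the Jordan block sizes in large characteristic, and can be read from \cite[Table 9]{Law95}. The classes whose labels begin with $E_8$ are the distinguished ones, that is, they meet no proper Levi subgroup.

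\begin{table}[ht]
\begin{center}
\begin{tabular}{llc}
\hline Class & $j$, with multiplicity $a_j$ & $\sum a_j$\\ \hline
$E_8$ & $1,7,11,13,17,19,23,29$ & 8\\
$E_8(a_1)$ & $1,5,7,9,11,13,14,17,19,23$ & 10\\
$E_8(a_2)$ & $1,3,5,7,8,9,11^2,13,14,17,19$ & 12\\
$E_8(a_3)$ & $1^2,4,5^2,7,8,9^2,11,13^2,14,17$ & 14\\
$E_8(a_4)$ & $1,2,3,4,5^2,7^3,8,9^2,11^2,13,14$ & 16\\
$E_8(b_4)$ & $1^2,2,3^2,5^3,6,7^2,8^2,9,10,11^2,13$ & 18\\
$E_8(a_5)$ & $1^3,2,3,4,5^4,6^2,7^3,8,9,10,11^2$ & 20\\
$E_8(b_5)$ & $1^4,2,3^2,4^3,5^3,7^3,8^3,9^2,11$ & 22\\
$E_8(a_6)$ & $1^3,2,3^5,4^3,5^3,6^3,7^3,8,9^2$ & 24\\
$D_7(a_1)$ & $0,1^4,2^2,3^3,4^3,5^6,6,7^3,8^2,9$ & 26\\
$E_8(b_6)$ & $1^4,2^4,3^5,4^3,5^6,6^2,7^3,8$ & 28\\
$E_6$ & $0^{14},1,4^7,5,7,8^7,11$ & 32\\
$D_5+A_2$ & $0,1^8,2^5,3^5,4^5,5^7,6^2,7$ & 34\\
$E_6(a_1)$ & $0^8,1,2^7,3,4^7,5^2,6^6,7,8$ & 34\\
$A_6$ & $0^6,1^5,2^3,3^{13},4^3,5^5,6^3$ & 38\\
$E_8(a_7)$ & $1^{10},2^{10},3^{10},4^6,5^4$ & 40\\
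$D_5$ & $0^{21},1,2^8,3,4^7,5^9,7$ & 48\\
$E_6(a_3)$ & $0^{14},1^3,2^{15},3^8,4^8,5^2$ & 50\\
$D_4+A_2$ & $0^8,1^{14},2^7,3^{14},4^6,5$ & 50\\
$A_4+A_2$ & $0^6,1^{18},2^{14},3^{13},4^3$ & 54\\ \hline
\end{tabular}
\end{center}
\caption{Even unipotent classes of $E_8$ with centralizer of dimension at most $60$}\label{tab:even}
\end{table}

The last lemma of this section reduces Lie primitivity to a question about centralizers.

\begin{lem}\label{lem:primitive}
Let $p\geq 13$, suppose that the characteristic does not divide $|H|$, and let $H\leq G$ have finite centralizer.
\begin{enumerate}
\item If $p=13,19,31$ then $C_G(H)$ contains no involution.
\item If $C_G(H)=1$ and $p>13$ then $H$ is Lie primitive.
\item If $C_G(H)=1$ and $N_G(H)\cong\PGL_2(13)$ then $N_G(H)$ is Lie primitive.
\end{enumerate}
\end{lem}
\begin{proof}
The hypotheses imply that $H$ is $G$-irreducible, and that it projects non-trivially to each simple factor of a semisimple overgroup. As $\SL_2(p)$ has no non-trivial representation of degree less than $6$, no such factor has type $A_1$, $A_2$, $A_4$ or $B_2$.

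An involution has centralizer $A_1E_7$ or $D_8$. So if (1) fails then $H$ is irreducible in $D_8$, and $16$ is a sum of degrees of distinct orthogonal irreducible representations of $\SL_2(p)$. For $p=13$ the available degrees are $1$ (once), $7$ (twice), $12$, $13$ and $14$. For $p=19,31$ only the trivial representation is available. In no case can we make $16$.

Let $C_G(H)=1$, and let $X$ be a maximal closed subgroup of positive dimension containing $H$. We consult the list in \cite{LS04}. The order of $X/X^\circ$ is prime to $p$, so $H\leq X^\circ$ and $Z(X^\circ)=1$. Together with the first paragraph, this leaves only $X=G_2F_4$. Projecting to $G_2$ gives a non-trivial representation of $H$ of degree $7$. This forces $p=13$, and the representation does not extend to $\PGL_2(13)$.
\end{proof}

\section{Deformation rings}\label{sec:def}

In this section $\ell$ is any prime, $k=\bar\F_\ell$, and $W$ is the ring of Witt vectors of $k$. Let $K$ be an algebraic closure of the fraction field of $W$, with valuation ring $\cO$. We fix an isomorphism $K\cong\C$. Every finite subgroup of $G(K)$ is conjugate to a subgroup of $G(\cO)$ \cite[Section 5]{Ser}, and so may be reduced modulo $\ell$.

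Let $\Gamma$ be a finite group and let $\bar\rho:\Gamma\to G(k)$ be $G$-irreducible, with $L(G)^\Gamma=0$. Write $h^i=\dim H^i(\Gamma,L(G))$. A \emph{deformation} of $\bar\rho$ is a lift to a complete local $W$-algebra, up to conjugation by elements that reduce to $1$. By \cite{Maz,Til} there is a universal deformation ring, of the form
\[ \cR=W[[x_1,\dots,x_{h^1}]]/(f_1,\dots,f_{h^2}).\]
Let $\Omega$ be the set of $W$-algebra homomorphisms $\cR\to\cO$. The finite group $A=C_G(\bar\rho(\Gamma))$ acts on $\cR$ and on $\Omega$ by conjugation.

\begin{lem}\label{lem:def}
With this notation, the following hold.
\begin{enumerate}
\item The ring $\cR/\ell\cR$ has finite dimension over $k$, and $|\Omega|\leq\dim\cR/\ell\cR$. If $h^2\leq h^1$ then $\cR$ is free over $W$ and equality holds, so that $\Omega$ is non-empty.
\item The $G(K)$-classes of lifts of $\bar\rho$ correspond to the orbits of $A$ on $\Omega$. The centralizer of a lift is isomorphic to its stabilizer in $A$.
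\item An element of $A$ of order prime to $\ell$ that acts trivially on $H^1(\Gamma,L(G))$ acts trivially on $\Omega$.
\end{enumerate}
\end{lem}
\begin{proof}
The orbit of $\bar\rho$ in $\Hom(\Gamma,G)$ is closed and has dimension $\dim G$ \cite{Ric}, so it lies in the closure of no other orbit. There are only finitely many closed orbits \cite{Mar}, so it is also open. Hence $\cR/\ell\cR$ has Krull dimension $0$, and the inequality follows. If $h^2\leq h^1$ then the $f_i$ and $\ell$ form a regular sequence, so $\cR$ is free. The algebra $\cR[1/\ell]$ is reduced, because $\Hom(\Gamma,G)$ is smooth in characteristic $0$. This proves (1).

Suppose that $g\in G(K)$ conjugates one lift to another. By the Cartan decomposition, $g=g_1\lambda(\varpi)g_2$ with $g_i\in G(\cO)$, $\lambda$ a cocharacter and $\varpi\in\cO$ a non-unit. As both lifts are integral, a conjugate of $\bar\rho(\Gamma)$ lies in the parabolic subgroup defined by $\lambda$. So $\lambda=0$ and $g\in G(\cO)$, and $g$ reduces to an element of $A$. If $g\neq1$ centralized a lift and reduced to $1$, its leading term would be a non-zero vector of $L(G)^\Gamma$. This proves (2).

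The element in (3) acts unipotently on each Artinian quotient of $\cR$ by a power of the maximal ideal. Having order prime to $\ell$, it acts trivially.
\end{proof}

Producing lifts from finiteness and a count of relations, as in (1), is a familiar device for Galois representations; see \cite{KW}. Away from characteristic $p$ the count is automatic for our groups.

\begin{prop}\label{prop:lift}
Suppose that $\ell\neq p$, and that $\bar\rho:H\to G(k)$ is $G$-irreducible with $L(G)^H=0$. Then $\bar\rho$ lifts to a homomorphism $\rho:H\to G(\cO)$, and the centralizer of $\rho(H)$ embeds in that of $\bar\rho(H)$.
\end{prop}
\begin{proof}
Take $\Gamma=\SL_2(p)$. A non-trivial Sylow $\ell$-subgroup of $\Gamma$ is either generalized quaternion, or cyclic with automizer of order $2$. So the Tate cohomology of $\Gamma$ in characteristic $\ell$ has period dividing $4$. Since $L(G)$ is self-dual, Tate duality gives
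\[ H^2(\Gamma,L(G))\cong\hat H^{-2}(\Gamma,L(G))\cong H^1(\Gamma,L(G))^*.\]
By Lemma \ref{lem:def} there is a lift $\rho$, and reduction is injective on its centralizer. In particular $\rho(-1)=1$.
\end{proof}

\section{$\PSL_2(p)$ in characteristic $p$}\label{sec:charp}

From here until Section \ref{sec:finite} we take $\ell=p$. Note that a $J$-irreducible subgroup of an exceptional group $J$ fixes no non-zero vector of $L(J)$. Indeed, it would fix the semisimple and nilpotent parts, and since $p\geq7$ a non-zero vector of either kind has its stabilizer in a proper parabolic subgroup.

We first need a case of the extension problem of Seitz and Testerman \cite{ST}.

\begin{lem}\label{lem:extend}
Let $\bar\rho:H\to G(k)$ be non-trivial and $G$-completely reducible. If $p=7$, assume that $\bar\rho(u)$ lies in neither $A_6$ nor $A_6+A_1$. Then $\bar\rho$ is the restriction of an optimal homomorphism $\SL_2\to G$.
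\end{lem}
\begin{proof}
Identify $H$ with its image, and choose a Levi subgroup $L$ in which it is irreducible. Let $J_0$ be minimal among the connected reductive subgroups of $L$ containing $H$. Then $J_0$ is semisimple and $H$ is $J_0$-irreducible. Let $J$ be an adjoint simple quotient of $J_0$. The image of $H$ is $J$-irreducible, and lies in no proper connected reductive subgroup of $J$.

We claim that $J$ has type $A_1$. If $J$ is classical then the natural module is a simple $\SL_2(p)$-module or an orthogonal sum of simple modules, and the claim follows from Steinberg's restriction theorem. So suppose that $J$ is exceptional. By \cite[Theorem 1]{BT}, a subgroup $\PSL_2(p)$ of $J$ containing a regular unipotent element lies in an $A_1$ subgroup or a proper parabolic subgroup. Hence $u$ is not regular in $J$.

\medskip\noindent\textbf{Step 1: Averaging.}
The $p'$-group $\langle t\rangle$ acts, by conjugation on both source and target, on the optimal homomorphisms $\psi:\SL_2\to J$ with $\psi(u)=u$. These form a torsor under a connected unipotent group by (O1), so we may choose $\psi$ fixed by $t$. Let $m$ be its highest weight on $L(J)$. By (O2), $m\leq 2p-2$. The weighted Dynkin diagrams show that $m\geq 2p-3$ only for $p=7$ and the classes $A_6$ of $E_7$, and $A_6$ and $A_6+A_1$ of $E_8$. These are excluded by hypothesis (if $J=E_7$ then $J_0\leq A_1E_7$), so $m\leq 2p-4$.

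Embed $H$ diagonally in $J\times\PGL_2$. Let $\Delta$ be the image of $\SL_2$ under $x\mapsto(\psi(x),x)$, and let $\lambda$ be the cocharacter of $\Delta$ given by the diagonal torus. Then $u\in\Delta$. Let $M$ be a module for $J\times\PGL_2$ whose $\lambda$-weights are at most $2p-2$, and let $v\in M$ be fixed by $\Delta$ and by $t$. The vector
\[ v^\sharp=\sum_{h\in H/B}hv=v+(u-1)^{p-1}wv\]
is fixed by $H$. Since $u-1$ raises weights by at least $2$, this is the sum of terms of positive weight and the vector
\[ v_0=v+E^{p-1}y\]
of weight $0$. Here $E$ is the raising operator of $\Delta$, and $y$ is the component of $wv$ of weight $-(2p-2)$. The vector $y$ generates a quotient of the Weyl module of highest weight $2p-2$, whose zero weight space is a trivial submodule. Hence $v_0$ is fixed by $\Delta$.

\medskip\noindent\textbf{Step 2: The class of $u$.}
Take $M=L(J)$, so that $y=0$. As $H$ fixes no non-zero vector, $v=0$. Thus $t$ has no non-zero fixed vector on the Lie algebra of the reductive group $C_J(\psi(\SL_2))^\circ$, which must therefore be a torus. The non-regular classes with this property and with $m=2p-4$ are the following.
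\begin{center}
\begin{tabular}{cll}
\hline $p$ & Classes & Dynkin indices\\ \hline
$7$ & $F_4(a_2)$, $D_5(a_1)$ in $E_6$, $E_6(a_3)$, $E_7(a_5)$, $E_8(a_7)$ & $36,30,36,39,40$\\
$11$ & $E_7(a_3)$, $D_7(a_1)$, $E_8(a_6)$ & $111,112,120$\\
$13$ & $E_7(a_2)$, $E_8(b_5)$, $E_8(a_5)$ & $159,160,184$\\
$19$ & $E_8(a_3)$ & $400$\\ \hline
\end{tabular}
\end{center}
In each case the index is prime to $p$.

\medskip\noindent\textbf{Step 3: A connected overgroup.}
Now take $M=\Hom(\mathfrak{sl}_2,L(J))$ and $v=d\psi$. We first check that $v_0\neq0$. If $m<2p-4$ then $v_0=v$. Otherwise, use the invariant form on $M$ given by the Killing forms. We have $(v,v_0)=(v,v)$ since $Ev=0$. This is a unit times the Dynkin index, so it is non-zero by Step 2.

The stabilizer $S$ of $v^\sharp$ in $J\times\PGL_2$ contains $H$, so it lies in no proper parabolic subgroup. By Kempf's theorem \cite{Kem}, the orbit of $v^\sharp$ is closed. It therefore contains $v_0=\lim_{s\to0}\lambda(s)v^\sharp$. By \cite[Theorem 3.3]{BMRT}, a limit along $\lambda$ that stays in the orbit is conjugate to the original vector under the unipotent radical $Q$ of the parabolic subgroup defined by $\lambda$. So $S$ contains a $Q$-conjugate of $\lambda$. This cocharacter contracts $u\in Q\cap S$ to $1$. Hence $u\in S^\circ$, and so $H\leq S^\circ$.

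The projection of $S^\circ$ to $J$ is reductive, as it contains the $J$-irreducible group $H$. It is proper, as it stabilizes the image of $v^\sharp$, which is non-zero and of dimension at most $3$. This contradiction proves the claim.

\medskip\noindent\textbf{Step 4: Untwisting.}
As all factors of $J_0$ have type $A_1$, the map $\bar\rho$ extends to a homomorphism $\Phi:\SL_2\to L$. Choose $\Phi$ so that its cocharacter is as short as possible. It is $L$-irreducible, so (O3) factorizes it into Frobenius twists of commuting optimal homomorphisms $\psi_i:\SL_2\to G$. By uniqueness these are centralized by $Z(L)$, so they map into $L$. Their untwisted product also extends $\bar\rho$. The cocharacters of the $\psi_i$ are mutually orthogonal, so this product has a shorter cocharacter unless there were no twists. Hence there is a single, untwisted factor, and $\Phi$ is optimal.
\end{proof}

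Let $\psi:\SL_2\to G$ be optimal with $\psi(-1)=1$. By (O2), $L(G)$ is the sum of a projective $kH$-module and $a_j-a_{p-1-j}$ copies of $L(2j)$ for each $j<n$. The Sylow $p$-subgroups of $H$ intersect trivially, so restriction to $B$ is an isomorphism on $H^i$ for $i\geq1$. Computing over $B$, we find that among these $L(2j)$ only $L(p-3)$ has non-zero $1$-cohomology and only $L(2)$ has non-zero $2$-cohomology, each of dimension $1$. Thus
\begin{equation}\label{eq:h}
h^1=a_{n-1}-a_{n+1},\qquad h^2=a_1-a_{p-2}.
\end{equation}
The element $\mathrm{diag}(c,1)$ of $\PGL_2(p)$ acts on $H^1(\langle u\rangle,L(p-3))$ as $c^{-n}$. So $\PGL_2(p)/H$ acts on $H^1(H,L(G))$ by the sign character.

The next result is what allows us to count.

\begin{prop}\label{prop:quadrics}
Suppose that $\psi$ is optimal and that $\bar\rho=\psi|_H$ is $G$-irreducible. Then $\cR/p\cR$ is the quotient of a polynomial ring in $h^1$ variables by an ideal generated by quadratic forms. Consequently $|\Omega|\leq 2^{h^1}$. If $h^1=h^2=1$ then $|\Omega|=2$, and the outer automorphism of $H$ swaps the two points.
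\end{prop}
\begin{proof}
Restriction to $B$ is an isomorphism on $H^1$ and $H^2$. So $\cR/p\cR$ is a hull for the deformations of $\bar\rho|_B$ over Artinian local $k$-algebras. We compute a hull by passing to the Lie algebra.

Let $\Lambda:G\to L(G)$ send $g$ to the orthogonal projection of $\Ad(g)$ onto $\ad L(G)$, with respect to the trace form. This makes sense since $p\geq7$. The map $\Lambda$ is equivariant and defined over $\F_p$, with $\Lambda(1)=0$ and $d\Lambda_1=\mathrm{id}$. Any morphism with these properties is \'etale at $1$, and hence at every unipotent element. It also takes $p$th powers to $[p]$th powers, because on a split maximal torus and its Lie algebra both operations are the Frobenius map.

For $g$ of $p$-power order over an Artinian local $k$-algebra, put
\[ \log g=-\sum_{\omega}\omega^{-1}\Lambda(g^\omega),\]
where $\omega$ runs over the $(p-1)$th roots of unity in $\Z_p$. Over a given algebra we may replace each $\omega$ by a close enough integer, and then $\log$ is another morphism with the properties above. In addition $\log(g^\omega)=\omega\log g$. Finally $\log\psi(u)=e$: the sum picks out the terms of $\Lambda(\psi(u))$ of weights $2,2p,\dots$, and $L(G)$ has no weight above $2p-2$.

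Let $\mathfrak g(j)$ be the weight space of weight $2j$ in $L(G)$, so that $|j|\leq 2n$. Let $\mathfrak g_i$ be the sum of the $\mathfrak g(j)$ with $j\equiv i\bmod n$. In a deformation of $\bar\rho|_B$ we may keep the image of $t$ constant. By means of $\log$, the deformations become the lifts $X$ of $e$ in $\mathfrak g_1$ with $X^{[p]}=0$, up to conjugation by the formal group of $C_G(t)$. Choose a graded complement $V$ to $[\mathfrak g_0,e]$ in $\mathfrak g_1$. Then a hull is the completion of $k[V]/I$, where $I$ is generated by the coordinates of $(e+v)^{[p]}$, for $v$ the generic point of $V$.

By (O2), $V\subseteq\mathfrak g(1-n)\oplus\mathfrak g(1-2n)$. Give the coordinates on these two parts degrees $n$ and $2n$ respectively. The vector $z=(e+v)^{[p]}$ lies in $\mathfrak g_1$, and its component in $\mathfrak g(j)$ is homogeneous of degree $p-j$. Let $\mathfrak m$ be the ideal of the origin. The identity $[e,z]=-[v,z]$ and (O2) show that the components of $z$ with $j<0$ have their coordinates in $\mathfrak mI$. By Nakayama's lemma, $I$ is generated by the components with $j=n+1$ and $j=1$, which have degrees $n$ and $2n$.

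Use the linear terms of these generators to eliminate as many variables as possible. This leaves $h^1$ variables, and relations that are quadratic forms in the variables of degree $n$. No variable of degree $2n$ survives, since it would occur in no relation and $\cR/p\cR$ is finite-dimensional. This proves the first statement.

As the quotient is finite-dimensional, $h^1$ general members of the space of quadrics form a regular sequence. So $\dim\cR/p\cR\leq2^{h^1}$, with equality if $h^1=1$. Now apply Lemma \ref{lem:def}(1). If $h^1=h^2=1$ then $\cR$ embeds in $\cO\times\cO$. The outer automorphism of $H$ acts non-trivially on $H^1$, hence on $\cR$, so it swaps the two points.
\end{proof}

\section{Reduction modulo $p$}\label{sec:types}

Call a homomorphism $\rho:H\to G(K)$ \emph{fixed-point free} if $L(G)^H=0$, or equivalently if its centralizer is finite. We write $\mathcal E$ for the set of conjugacy classes of such homomorphisms.

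\begin{prop}\label{prop:types}
Let $\rho:H\to G(\cO)$ be fixed-point free. The semisimplification of its reduction is $\psi|_H$ for an optimal $\psi$, with $\psi(u)$ in one of the following classes.
\begin{center}
\begin{tabular}{cl}
\hline $p$ & Classes\\ \hline
$7,11$ & $E_8(a_7)$\\
$13$ & $E_8(a_5)$, $E_8(b_6)$, $D_5+A_2$\\
$17$ & $E_8(a_4)$, $E_8(a_5)$, $E_8(b_6)$, $E_8(a_6)$\\
$19$ & $E_8(a_4)$, $E_8(a_3)$, $E_8(b_5)$, $E_8(a_6)$\\
$29$ & $E_8(a_1)$, $E_8(a_2)$, $E_8(a_3)$, $E_8(a_4)$\\
$31$ & $E_8$, $E_8(a_1)$, $E_8(a_2)$, $E_8(a_3)$, $E_8(a_4)$\\
$41$ & $E_8$, $E_8(a_1)$, $E_8(a_2)$\\
$61$ & $E_8$\\ \hline
\end{tabular}
\end{center}
\end{prop}
\begin{proof}
We check the hypothesis of Lemma \ref{lem:extend} for $p=7$. By Lemma \ref{lem:numerics}, $t$ and $t'$ have fixed spaces of dimensions $80$ and $60$. Half the difference is the multiplicity of the Steinberg module, so modulo $7$ there are ten Steinberg summands in $L(G)$.

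The classes $A_6$ and $A_6+A_1$ have thirty-five Jordan blocks of size $7$ \cite{Law95}. For these, the restriction of $L(G)$ to $B$ would be the sum of thirty-five projective indecomposable modules and a self-dual module of dimension $3$. The element $t$ fixes at least a $2$-space in each projective summand, a $3$-space in each Steinberg summand, and a line in the last summand. This gives a fixed space of dimension at least $81$, a contradiction.

So Lemma \ref{lem:extend} applies for all $p$. The class of $\psi(u)$ is even, and $a_j=0$ for $j\geq p$. By Lemma \ref{lem:numerics},
\begin{equation}\label{eq:test}
\sum_j a_j\left(1+2\lfloor j/m\rfloor\right)=d(m)\qquad\text{for } m=n,\,n+1.
\end{equation}
Since $d(n+1)\leq60$, the class is in Table \ref{tab:even}. Testing its rows gives the list.
\end{proof}

We call the class of $\psi(u)$ the \emph{type} of $\rho$. For four of the primes the type is detected by the eigenvalues on $L(G)$ of one element. In the table below, $\zeta$ is the lift to $K$ of a non-trivial eigenvalue of that element on $L(2)$. The multiplicities are computed from Table \ref{tab:even}, with the types in the order of Proposition \ref{prop:types}.
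\begin{center}
\begin{tabular}{ccccccc}
\hline $p$ & Element & Eigenvalues & First & Second & Third & Fourth\\ \hline
$13$ & $t'$ & $\zeta,\zeta^2,\zeta^3$ & $35,35,36$ & $35,36,35$ & $36,35,35$ & \\
$17$ & $t'$ & $\zeta,\zeta^2,\zeta^4$ & $27,29,28$ & $28,27,29$ & $29,28,27$ & $27,27,27$\\
$19$ & $t$ & $\zeta,\zeta^2,\zeta^4$ & $27,29,28$ & $28,27,29$ & $29,28,27$ & $27,27,27$\\
$29$ & $t$ & $\zeta,\zeta^3,\zeta^5$ & $18,18,19$ & $18,19,18$ & $19,18,18$ & $18,18,18$\\ \hline
\end{tabular}
\end{center}
Field automorphisms of $K$ act on $\mathcal E$, preserving the isomorphism types of centralizers and normalizers. They induce the cyclic permutations of each triple of multiplicities. This proves the following lemma.

\begin{lem}\label{lem:galois}
For $p=13,17,19,29$, Galois conjugation gives bijections between the members of $\mathcal E$ of the first three types.
\end{lem}

In particular we never need to work with $D_5+A_2$, the only type that is not distinguished.

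\begin{lem}\label{lem:irreducible}
Let $\psi$ be optimal, with $\psi(u)$ in a distinguished class listed in Proposition \ref{prop:types}. Suppose that $p\geq13$, or that some member of $\mathcal E$ has this type. Then $\bar\rho=\psi|_H$ is $G$-irreducible, and its centralizer $A$ is $C_G(\psi(\SL_2))$. The members of $\mathcal E$ of this type correspond to the orbits of $A$ on $\Omega$.
\end{lem}
\begin{proof}
A completely reducible subgroup containing a distinguished unipotent element is irreducible, and a homomorphism whose semisimplification is irreducible is itself irreducible. This deals with the case where the type occurs in $\mathcal E$. For $p\geq13$, apply Lemma \ref{lem:extend} to the semisimplification of $\bar\rho$. It has the same Brauer character as $\bar\rho$, so its class satisfies (\ref{eq:test}). By the table above this class is not $D_5+A_2$, so it is distinguished, and again $\bar\rho$ is irreducible.

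By irreducibility $A$ contains no non-trivial unipotent element. It lies between $C_G(\psi(\SL_2))$ and $C_G(\psi(u))$, so it equals the former by (O1). Since $\bar\rho$ has no non-zero fixed vector, its lifts are fixed-point free. The last statement is now Lemma \ref{lem:def}(2).
\end{proof}

Thus $A$ is the component group of the centralizer of $\psi(u)$. It is trivial for $E_8$, $E_8(a_1)$ and $E_8(a_2)$, and has order $2$ for $E_8(a_3)$, $E_8(a_4)$ and $E_8(a_5)$. It is $\Sym(3)$ for $E_8(a_6)$ and $\Sym(5)$ for $E_8(a_7)$.

The proof of Lemma \ref{lem:def}(2) shows that an irreducible reduction is unique up to conjugacy. Hence the type depends only on the conjugacy class of the subgroup $\rho(H)$.

\begin{lem}\label{lem:count}
In the situation of Lemma \ref{lem:irreducible}, suppose that $p\geq13$ and $h^1=1$.
\begin{enumerate}
\item If $A=1$ and $h^2=1$, then there are two classes of homomorphisms of this type. They give one class of subgroups, and $N_G(H)=H$.
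\item If $|A|=2$, $p\in\{13,19,31\}$ and $\Omega\neq\emptyset$, then there is one class of homomorphisms of this type. It has $C_G(H)=1$ and $N_G(H)\cong\PGL_2(p)$.
\item If the type is $E_8(a_6)$, or if it is $E_8(a_4)$ and $p=17,29$, then every homomorphism of this type has a non-trivial centralizer.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from Proposition \ref{prop:quadrics}. In (2) we have $|\Omega|\leq2$, and $A$ acts freely on $\Omega$ by Lemma \ref{lem:primitive}(1). So there is a single orbit, and the corresponding class must be stable under $\Aut(H)=\PGL_2(p)$.

For (3) we use Lemma \ref{lem:def}(3). An element of order $3$ in $\Sym(3)$ acts trivially on a $1$-dimensional space. The class $E_8(a_4)$ contains the regular unipotent elements of $D_8$, and $A$ is the centre of this $D_8$. The values of $j$ for the summand $L(D_8)$ are the exponents $1,3,5,7,7,9,11,13$. For $p=17,29$, formula (\ref{eq:h}) applied to this summand gives $\dim H^1(H,L(D_8))=1$. So $A$ acts trivially on all of $H^1(H,L(G))$.
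\end{proof}

\section{$\PSL_2(7)$, $\PSL_2(11)$ and $\PSL_2(17)$}

\begin{prop}
If $p=7,11,17$ then every subgroup $H\cong\PSL_2(p)$ of $G(\C)$ has a non-trivial centralizer.
\end{prop}
\begin{proof}
We may assume that $H$ is fixed-point free. For $p=7,11$ the type is $E_8(a_7)$. By (\ref{eq:h}), $h^1=4$ for $p=7$ and $h^1=6$ for $p=11$. So $|\Omega|\leq64$ by Proposition \ref{prop:quadrics}, and $A\cong\Sym(5)$ has no regular orbit on $\Omega$. Now apply Lemma \ref{lem:def}(2).

For $p=17$ we may assume by Lemma \ref{lem:galois} that the type is $E_8(a_4)$ or $E_8(a_6)$. In both cases $h^1=a_7-a_9=1$, and Lemma \ref{lem:count}(3) applies.
\end{proof}

\section{$\PSL_2(13)$, $\PSL_2(19)$ and $\PSL_2(29)$}

Write $\zeta_m$ for a primitive $m$th root of unity.

\begin{prop}\label{prop:new}
Let $p=13,19,29$. There are exactly three classes of subgroups $H\cong\PSL_2(p)$ of $G(\C)$ with $C_G(H)=1$. The corresponding homomorphisms are determined up to conjugacy by their characters on $L(G)$. Moreover, the following hold.
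\begin{enumerate}
\item If $p=13$ then $N_G(H)\cong\PGL_2(13)$, the character field is $\Q(\zeta_7+\zeta_7^{-1})$, and $H$ lies in $G_2F_4$.
\item If $p=19$ then $N_G(H)\cong\PGL_2(19)$ and the character field is $\Q(\zeta_9+\zeta_9^{-1})$.
\item If $p=29$ then $N_G(H)=H$ and the character field is $\Q(\zeta_7+\zeta_7^{-1},\sqrt{29})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $p=13$. For the type $E_8(a_5)$ we have $h^1=4-3=1$ and $h^2=3-2=1$. So $\Omega\neq\emptyset$, and Lemma \ref{lem:count}(2) gives one class of homomorphisms, with normalizer $\PGL_2(13)$. By Lemma \ref{lem:galois} there are three classes in all. They are Galois conjugate and are distinguished by the trace of $t'$, which gives the character field.

The class $E_8(a_5)$ contains the regular unipotent elements of $G_2F_4$, and we may take $\psi$ to be principal in this subgroup. The exponents of $G_2F_4$ are $1,1,5,5,7,11$, so (\ref{eq:h}) gives $h^1=h^2=1$ here as well. The proof of Lemma \ref{lem:def}(1) then produces a lift inside $G_2F_4$. Its Galois conjugates represent all three classes.

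\medskip

Let $p=19$. For the type $E_8(a_6)$ we have $h^1=1$, so the centralizer is non-trivial by Lemma \ref{lem:count}(3). For $E_8(a_4)$ we have $h^1=h^2=1$. We conclude as before, using the trace of $t$.

\medskip

Let $p=29$. For the type $E_8(a_4)$ we have $h^1=1$, so the centralizer is non-trivial by Lemma \ref{lem:count}(3). For $E_8(a_1)$ we have $h^1=h^2=1$, and Lemma \ref{lem:count}(1) applies. By Lemma \ref{lem:galois} we obtain six classes of homomorphisms and three classes of subgroups.

By (\ref{eq:dim}), $\dim L(G)^u=10$. Since $28$ does not divide $238$, the trace of $u$ is irrational, and so it generates $\Q(\sqrt{29})$. The character values on $\langle t\rangle$ generate $\Q(\zeta_7+\zeta_7^{-1})$. Hence the character has at least six Galois conjugates. There are only six classes, so they have distinct characters and the field is as stated.
\end{proof}

\section{$\PSL_2(31)$, $\PSL_2(41)$ and $\PSL_2(61)$}

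\begin{prop}
If $p=31,41,61$ then every fixed-point-free subgroup $H\cong\PSL_2(p)$ of $G(\C)$ has trivial centralizer, and there is exactly one class of subgroups of each type. We have $N_G(H)\cong\PGL_2(p)$ if $p=31$ and the type is $E_8$, $E_8(a_3)$ or $E_8(a_4)$, and $N_G(H)=H$ otherwise.
\end{prop}
\begin{proof}
By (\ref{eq:h}) we have $h^1=h^2=1$, and Lemma \ref{lem:count} gives the result, except for two types with $p=31$. For the type $E_8$ we have $h^1=h^2=0$. So there is a unique lift, which is stable under $\Aut(H)$; this is Serre's subgroup. For $E_8(a_3)$ we have $h^1=1$ and $h^2=2$. By Lemma \ref{lem:count}(2) it is enough to show that $\Omega\neq\emptyset$, or equivalently that $\bar\rho|_B$ lifts.

Let $\Gamma=\Z_p\rtimes\langle t\rangle$, where $t$ acts as a root of unity $\omega\in\Z_p$ of order $15$, chosen so that $B$ is a quotient of $\Gamma$. On $L(G)$ the group $\Gamma$ has $H^0=H^2=0$, and $H^1$ has dimension $a_{14}+a_{29}=1$. So its universal deformation ring is $W[[x]]$. Let $g\in G(W[[x]])$ be the image of $1\in\Z_p$. We need a point of the open unit disc at which $g^p=1$.

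At any such point, the semisimple part $s$ of $g$ is topologically unipotent and is conjugate to $s^\omega$. Place $s$ in a maximal torus, with cocharacter lattice $Y$. Then some element of the Weyl group raises $s$ to the power $\omega$. If $s\neq1$, that element has an eigenvalue of order $15$, so its characteristic polynomial is the fifteenth cyclotomic polynomial. It follows that $s=\mu(c)$ for a principal unit $c$, where $\mu$ generates the $\omega$-eigenline in $Y\otimes\Z_p$. The orbit of any root under this Weyl group element generates a subsystem of rank $8$, whose lattice has index prime to $31$. So no root vanishes on $\mu$ modulo $p$. Hence each of $s$ and $s^p$ is either trivial or regular.

Let $D$ be the regular class function on $G$ whose restriction to a maximal torus is
\[ \prod_{\beta}(1+\beta+\dots+\beta^{p-1}),\]
the product being over all roots $\beta$. Modulo $p$ it is $\prod(1-\beta)^{p-1}$, so $D(g)\in W[[x]]$ is not a unit. It is also non-zero modulo $p$. Otherwise the previous paragraph, applied over $k((x))$, would show that $g$ is unipotent modulo $p$. It would then have order $p$, as $p$ exceeds the Coxeter number, contradicting the finiteness of $\cR/p\cR$.

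By Weierstrass preparation, $D(g)$ has a zero in the open disc. There $s\neq1$, as $D(1)=p^{240}$, and $s^p$ is not regular. Thus $g=s$ and $g^p=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Table \ref{tab:main} follows from Lemma \ref{lem:numerics} and the last three propositions. If $C_G(H)=1$, then the only subgroups with socle $H$ are $H$ and $N_G(H)$. Lemma \ref{lem:primitive} and Proposition \ref{prop:new}(1) say which of them are Lie primitive.

Suppose that $C=C_G(H)\neq1$. Then $N_G(H)$ lies in the proper closed subgroup $N_G(C)$, which has positive dimension if $C$ is infinite. If $C$ is finite then, after Galois conjugation, it is a $p'$-group whose reduction centralizes $\psi(\SL_2)$. So $L(G)^C\neq0$, and again $N_G(C)$ has positive dimension.
\end{proof}

\section{The finite groups $E_8(q)$}\label{sec:finite}

Now let $G$ be the algebraic group over $\bar\F_\ell$, with $\ell\neq p$. Let $\sigma$ be the Frobenius endomorphism with $G^\sigma=E_8(q)$.

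\begin{proof}[Proof of Theorem \ref{thm:cross}]
Let $M$ be the maximal subgroup. Those maximal subgroups that arise from closed subgroups of positive dimension are listed in \cite{LS04,CST}, and none has socle $\PSL_2(p)$. So $H$ lies in no proper closed subgroup of positive dimension that is stable under $\sigma$ and $M$. By \cite[Proposition 4.5]{CrPSL} we have $L(G)^H=0$, and by \cite[Proposition 2.2]{LMS} the subgroup $H$ is completely reducible. Hence it is $G$-irreducible.

We claim that the finite group $C=C_G(H)$ is trivial. As $M$ is almost simple and is the full normalizer of $H$, we have $C^\sigma=1$. So $C$ is soluble \cite{Row}. If $C\neq1$, let $Z\neq 1$ be a characteristic elementary abelian subgroup of $C$. It consists of semisimple elements, because $H$ is irreducible, and so the component group of $C_G(Z)$ is soluble. Hence $H$ lies in $C_G(Z)^\circ$. This subgroup is proper and is stable under $\sigma$ and $M$, a contradiction.

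By Proposition \ref{prop:lift}, $H$ is the reduction of a subgroup of $G(\C)$ with trivial centralizer. Now apply Theorem \ref{thm:complex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maximal}]
Let $H$ be the socle of $N$. As $\ell\nmid|H|$, fixed-point-free subgroups are irreducible and have $h^1=h^2=0$. By Lemma \ref{lem:def}, reduction gives a bijection on classes of fixed-point-free homomorphisms, preserving centralizers and characters. (This is a case of Larsen's correspondence; see the appendix to \cite{GR98}.) So the description of the classes in Proposition \ref{prop:new} holds in $G$.

Such a class of homomorphisms is $\sigma$-stable exactly when its Brauer character is. By Proposition \ref{prop:new}, this happens exactly when $q$ satisfies the stated condition. As $C_G(H)=1$, the Lang--Steinberg theorem then gives exactly three classes of such subgroups $H$ in $G^\sigma$. Since $N_G(H)$ acts faithfully on $H$, it is also fixed pointwise by $\sigma$. By the proof of Theorem \ref{thm:cross}, any maximal subgroup with socle $H$ is one of these normalizers. It remains to prove that they are maximal.

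Let $M$ be a maximal subgroup of $G^\sigma$ containing $N=N_G(H)$. Then $M$ is Lie primitive by Lemma \ref{lem:primitive}, and it is not a subfield subgroup by the minimality of $q$. The exotic local subgroups and Borovik's subgroup have order prime to $p$. So by \cite{Bor,LS90}, $M$ is almost simple, with socle $S\geq H$ say.

If $S$ is of Lie type in characteristic $\ell$ then, as $\ell\geq5$, we have $S\cong\PSL_2(\ell^a)$ by \cite[Theorem 1.1]{CrMed}. This group does not contain $H$. So $S$ is one of the groups listed in \cite{LS99}. For $p=19,29$, the only one whose order is divisible by $|H|$ is $H$ itself.

For $p=13$, any other possibility is among $\PSL_2(27)$, ${}^3\!D_4(2)$, $G_2(3)$ and $Ru$. The first two contain no Frobenius group of order $78$. In the last two the elements of order $7$ are rational, whereas $t'$ has irrational trace on $L(G)$. Hence $S=H$ and $M=N$.
\end{proof}

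\end{document}
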